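# Spatial Anisotropy Changes the Amplitude of Three-Particle Annihilation

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Hard-core particles hop on the line, to the right with rate $h$ and to the left with rate $1-h$, and annihilate in groups of three neighbors with probability $q$. We prove that their density decays as $A(\ln t/t)^{1/2}$, where $A^{-2}=2\sqrt3\,\pi\,[1+(2h-1)^2/3]$. The amplitude is independent of $q$ and of the initial density, but varies continuously with the bias. Anisotropy thus preserves the marginal decay law and changes its leading coefficient. The change originates in the oblique reflection of the relative coordinates at hard-core contacts.

## 1. INTRODUCTION

The reaction $k\mathrm A\to$ inert on the line is expected to be fluctuation-dominated for $k=2$, marginal for $k=3$ and mean-field for $k>3$. Privman, Burgos and Grynberg [1] argued that biased hopping of hard-core particles leaves this classification intact and has no appreciable effect on the density $c(t)$. Their simulations covered $k=2$ and $4$. For instantaneous pair annihilation, independence of the bias is exact [2]. For two species, in contrast, bias combined with exclusion is found to alter the decay exponent [3,4].

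For isotropic hopping and $k=3$, Lee's renormalization group calculation [5] predicts

$$c(t)\sim\Big(\frac{\ln t}{4\sqrt3\,\pi Dt}\Big)^{1/2},\tag{1.1}$$

where $D$ is the diffusion constant. Vollmayr-Lee and Gildner [6] computed the leading correction and showed that Smoluchowski theory [7] gives the same amplitude. Rigorous asymptotics for partial and multiparticle reactions were obtained by van den Berg and Kesten and by Stephenson [8], in high dimensions and without exclusion. We know of no proof of the marginal law for the model of [1], and of no prediction that its amplitude depends on the bias.

**Theorem.** *Consider the model of* [1] *with $k=3$, hopping rates $h\in[0,1]$ and $1-h$, and reaction probability $q\in(0,1]$. Let the sites of $\mathbb Z$ be occupied independently with probability $\rho\in(0,1)$ at time $0$. Then, with $b=2h-1$,*

$$c(t)\sim z(t):=\Big(\frac{\ln t}{2\sqrt3\,\pi\,(1+b^2/3)\,t}\Big)^{1/2},\qquad t\to\infty.\tag{1.2}$$

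For $b=0$ this is (1.1) with $D=1/2$. For fully anisotropic hopping the density is smaller by the factor $\sqrt3/2$. The marginality conjectured in [1] therefore holds, while insensitivity to the bias fails at leading order.

Section 2 explains the amplitude, Section 3 contains the proof, and Section 4 discusses its scope.

## 2. PHENOMENOLOGICAL CONSIDERATIONS

We begin with scaling. A moving frame removes the drift of an isolated particle, but not the exclusion term $-bc^2$ in the current. This term displaces particles by about $bct$, which is comparable to $\sqrt t$ when $c\sim t^{-1/2}$. It is therefore marginal, as also noted in [4], and dimensional analysis allows $b$ to enter the amplitude.

To see how it enters, we use relative coordinates. Equations (2.1)–(2.3) are exact and are needed in the proof. Put $\bar h=1-h$. For three nonreacting particles let $g=(g_1,g_2)\in\mathbb Z_+^2$ count the vacancies between neighbors, and let $|g|=g_1+g_2$. The steps $(-1,0),(1,-1),(0,1)$ have rate $h$ and their opposites have rate $\bar h$. Steps leaving the quadrant are suppressed. The generator $\mathcal A$ preserves counting measure, and its transpose is obtained by exchanging $h$ and $\bar h$.

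In the interior, $\mathcal A\approx\partial_1^2-\partial_1\partial_2+\partial_2^2$. This operator annihilates holomorphic functions of $\zeta=g_1+\varpi g_2$, where $\varpi=e^{i\pi/3}$. On the walls $g_1=0$ and $g_2=0$ there are drifts $(1,-\bar h)$ and $(-h,1)$. Such obliquely reflected motions were studied in [9]. The derivatives of

$$f(g)=\ln|\zeta|+\beta\arg\zeta=\operatorname{Re}[(1-i\beta)\ln\zeta],\qquad\beta=b/\sqrt3,\tag{2.1}$$

along these drifts are proportional to $\pm(b-\sqrt3\beta)$, and so vanish. Set $f(0)=0$. Taylor expansion gives $\mathcal Af=O(|g|^{-3})$ in the interior and $O(|g|^{-2})$ on the walls.

For any function $Y$, invariance of counting measure gives

$$\sum_{|g|\le l}\mathcal AY=\sum_{|g|=l}\big[\bar h\,Y(g+e_1)+h\,Y(g+e_2)-Y(g)\big]=:\mathrm{Fl}_l(Y).\tag{2.2}$$

Along $|g|=l$ we have $d\zeta=\varpi^2dg_2$, and $\ln\zeta$ changes by $i\pi/3$. Since $i(\bar h+h\varpi)\varpi^{-2}=\frac{\sqrt3}2(1+i\beta)$,

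$$\mathrm{Fl}_l(f)=\gamma+O(1/l),\qquad\gamma=\frac{\pi(1+\beta^2)}{2\sqrt3}.\tag{2.3}$$

Finally, suppose heuristically that particles are uncorrelated at distances $R\approx\sqrt t$. Triples then react at rate $\gamma c^3/\ln R$ per site, so $\dot c\approx-6\gamma c^3/\ln t$. This gives (1.2).

The proof must justify this closure. It must also exclude large empty regions, which the rate equation would leave unchanged.

## 3. RIGOROUS RESULTS

We use the rules of [1] in continuous time. Each site has a right and a left Poisson clock, of rates $h$ and $\bar h$. When a clock rings at an occupied site, the particle hops in that direction if the target is vacant. Each ring is *reactive* with probability $q$. After a reactive attempt, successful or not, the particle and the next two in that direction are removed if they occupy three adjacent sites.

With the same clocks and initial state, the process is contained in the pure exclusion process ($q=0$). By reflection we take $b\ge0$. We write $m=c/z$. Constants $C$, and those implied by $\lesssim$ and $O$, may depend on $h,q,\rho$.

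We quote two facts about *symmetric* exclusion.

* **Liggett's inequality** [10, Ch. VIII]. From a fixed initial state, the probability that given sites are all occupied is at most the product of their occupation probabilities.
* **The logarithmic Sobolev inequality** [11]. For the uniform measure on $N$-particle configurations in $\ell$ consecutive sites, $\mathrm{Ent}(Y^2)$ is at most $C\ell^2$ times the Dirichlet form of $Y$, uniformly in $N$. Hence the same bound holds for $\mathrm{Var}\,Y$.

Throughout, $t$ is large, $\Lambda=\ln t$ and $\lambda=\ln\Lambda$. The letter $\omega$ denotes any factor bounded by $e^{C\lambda^2}$.

### 3.1. Three isolated particles

Let $Q$ be the generator of the gaps, killed upon reaction. The killing rate $\nu=-Q1$ equals $qh,\ q\bar h,\ q$ at $(1,0),(0,1),(0,0)$, and vanishes elsewhere. The transpose satisfies $Q^*1=-2q\delta_0$.

Give two triples the same attempts. The componentwise order of their gaps is preserved, and the triple with smaller gaps reacts no later. Outer neighbors suppress only moves that increase a gap. Hence a consecutive triple in the full system loses a member no later than it would react in isolation.

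Let $\mathcal E(Y)$ be the sum of squared nearest-neighbor differences of $Y$, and $\mathcal E_\sigma(Y)$ the same sum over $|g|\le\sigma$. We use the standard planar inequalities

$$|Y(g)-Y(0)|^2\lesssim\ln(2+|g|)\,\mathcal E(Y),$$

$$\big(\operatorname{avg}_{|g|\le R}Y^4\big)^{1/2}\lesssim\operatorname{avg}_{|g|\le\sigma}Y^2+\ln(2\sigma/R)\,\mathcal E_\sigma(Y),\qquad R\le\sigma.\tag{3.1}$$

The second follows from the Sobolev inequality by comparing averages on dyadic annuli.

**Lemma 1.** *For large $R$ put $\kappa=\gamma/\ln R$. There are functions $\varphi,\ J-1,\ W,\ W^*$ supported in $|g|\le CR$ such that:*

(a) $Q\varphi=W-\nu$ *and* $Q^*J\le-W^*J$;

(b) $|\varphi|\le2$, $\ (\ln R)^{-2}\le J\le2$, *and* $\mathcal E(\varphi)+\mathcal E(J)\le C$;

(c) $\|W\|_2+\|W^*\|_2\lesssim\kappa/R$, *and each of $\sum W$, $\sum W^*$, $\sum\nu J$ equals $\kappa[1+O((\ln R)^{-1/2})]$.*

*Moreover, if $1\le\ell\le t$, a triple with $|g|\le24\ell$ reacts by time $\Lambda\ell^2$ with probability at least $1/(C\Lambda)$.*

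*Proof.* For finitely supported $Y$,

$$-\sum YQY=\tfrac12\sum_{g\ne g'}Q(g,g')[Y(g')-Y(g)]^2+\tfrac12\sum(\nu+2q\delta_0)Y^2\gtrsim\mathcal E(Y)+Y(0)^2.$$

So there is a $\psi$, vanishing outside $\Omega=\{f<\ln R+2\}$, with $Q(f+\psi)=0$ in $\Omega$. Since $\sum|Qf|\sqrt{\ln(2+|g|)}<\infty$, testing this equation against $\psi$ gives $\mathcal E(\psi)+\psi(0)^2\le C$. Consequently $|\psi|\lesssim\sqrt{\ln R}$ and $\|\psi\|_2\lesssim R$. The maximum principle gives $0\le f+\psi\le\ln R+3$ in $\Omega$.

Let $\chi$ be a fixed smooth function of $f-\ln R$ that decreases from $1$ to $0$ on $[0,1]$. Since $f$ satisfies the wall conditions, $\mathcal A\chi=O(R^{-2})$ everywhere. Put

$$\varphi=\chi\,\frac{\ln R-f-\psi}{\ln R},\qquad W=Q\varphi+\nu.$$

Then $W$ is supported where $|g|\asymp R$, and there

$$|W|\lesssim\kappa\,[R^{-2}(1+|\psi|)+R^{-1}|\nabla\psi|].$$

This gives the bound on $\|W\|_2$. By (2.2), $\sum W=\mathrm{Fl}_l(f+\psi)/\ln R$ for $\sqrt R\le l\le R/C$. The energies of $\psi$ on these levels have a bounded sum, so $\mathrm{Fl}_l(\psi)^2\lesssim1/\ln R$ for some such $l$. Now (2.3) gives $\sum W$.

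Repeat the construction for $Q^*$. This reverses $\beta$ and leaves $\gamma$ unchanged. Put

$$J=1+\chi^*\,\frac{f^*+\psi^*+1/\ln R-\ln R}{\ln R}.$$

Then $Q^*J=-2q(\ln R)^{-2}\delta_0-W^*J$, with $W^*$ supported where $|g|\asymp R$. There $J=1+O((\ln R)^{-1/2})$, so $W^*$ is estimated like $W$. The identity $\sum\nu J=-\sum Q^*J$ completes (c).

For the last claim take $R=C_1\ell$ with $C_1$ large. By (3.1), some point of $[24\ell,48\ell]^2$ satisfies

$$f+\psi\le\ln\ell+C\sqrt{\ln C_1}\le\ln R.$$

By optional stopping, the triple started there reacts before leaving $\Omega$ with probability at least $2/(\ln R+2)$. Since $\mathcal A|g|^2\ge1$, the exit time has an exponential tail on the scale $R^2$. It thus exceeds $\Lambda\ell^2$ with probability at most $e^{-\Lambda/C}$. Monotonicity in the gaps finishes the proof. ∎

### 3.2. Density, range of dependence and correlations

"W.o.p." means with failure probability $O(t^{-p})$ for every $p$. Information travels at bounded speed, so in this subsection we may delete the particles initially outside $[-t^3,t^3]$. Positions here refer to the frame moving with velocity $b$.

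The attempts seen by different particles are independent Poisson processes, which we continue after removal. Let $B_j(s)$ be the number of right minus left attempts of particle $j$, minus $bs$. W.o.p., up to time $t$, every particle makes at most $\Lambda$ attempts per unit time, and

$$|B_j(s')-B_j(s)|\le\Lambda(\sqrt{|s'-s|}+1).$$

On this event the following holds, also for $q=0$.

**Displacement bound.** *If every interval of length $r$ holds at most $n$ particles, and $d:=\Lambda\sqrt{nT}+2\Lambda n\le r/2$, then no particle moves farther than $d$ during the next time $T$.*

Indeed, consider a violation, say to the left, at a time when all displacements so far are at most $d+2$. Follow the particle backward in time. At its last blocked right attempt switch to the blocking particle, and continue in this way. Between switches the position gains at least the increment of $B_j$, and each switch costs one site. By the Cauchy–Schwarz inequality, $n$ such pieces lose at most $d$.

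If the chain reaches the initial time within $n$ pieces, it ends at or to the right of the original starting point. Otherwise its $(n+1)$-st particle started at least $r$ to the right of that point, and is still to its right. In both cases there is no violation.

**Lemma 2.** *Put $r_*=\Lambda^{26}\sqrt t$.*

(a) *W.o.p., at every time $s\le t$, every interval of length $\sqrt s$ holds at most $\Lambda^7$ particles.*

(b) *Occupation numbers at time $t$ at distance greater than $3r_*$ have covariance $O(t^{-10})$.*

(c) $c(t)\ge\Lambda^{-27}t^{-1/2}$.

*Proof.* (a) Let $n=\lceil\Lambda^6\rceil$. Use successive stages $\ell=1,2,4,\dots$ of duration $\Lambda^3\ell^2$. We claim that at the start of stage $\ell$ each interval of length $r=n\ell$ holds at most $n$ particles. This is trivial for $\ell=1$. Given the claim, displacements during the stage are at most $r/2$. This follows from the displacement bound if $\ell\ge8\Lambda$, and from counting attempts otherwise.

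The particles ending the stage in a given interval of length $2r$ thus belong to a group of at most $3n$ consecutive particles, confined to length $4r$. Divide the stage into $\lfloor\Lambda^2\rfloor$ steps of length at least $\Lambda\ell^2$. While more than $n$ members survive, they include $n/7$ disjoint consecutive triples of span at most $24\ell$.

In each step, every such triple would react in isolation with probability at least $1/(C\Lambda)$, independently of the others. Each success removes a member of the group. If more than $n$ survived the whole stage, there would w.o.p. be more than $3n$ successes, which is impossible. This proves the claim. During the stage, intervals of length $r\ge\sqrt s$ hold at most $2n$ particles, which gives (a).

(b) Let $\Lambda^{16}\le r\le\sqrt s$ and $T\le r^2\Lambda^{-25}$. By (a), every interval of length $r$ contains an empty stretch longer than $2d+4$, where $d\le3r\Lambda^{-8}$. No interaction crosses the midpoint of this stretch during time $T$. We call such a midpoint a *cut*.

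Take two copies of the process that agree on an interval and share the clocks there. After time $T$ they still agree, except within $r$ of its ends. Sum these losses over dyadic time ranges, using bounded speed up to time $\Lambda^{32}$. The total is less than $r_*$.

Thus resampling the initial data and clocks outside a tube of half-width $r_*$ w.o.p. leaves the occupation at its center unchanged. Disjoint tubes give independent variables.

(c) Run two copies, with the origin initially occupied in one and vacant in the other. Their particle numbers always differ modulo 3, and w.o.p. they agree beyond distance $r_*+1$. So one of them has a particle within that distance. Each copy is the original process conditioned on an event of fixed positive probability. Hence $r_*c(t)\gtrsim1$. ∎

**Lemma 3.** *For fixed $p$, any $p$ distinct sites are all occupied at time $t$ with probability at most $\omega t^{-p/2}$.*

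*Proof.* First consider pure exclusion with $n\lesssim\Lambda^7$ particles. We use Nash's method in the form of [12]. By Liggett's inequality, the symmetric process has transition probabilities at most $B=(Cn/\sqrt\sigma)^n$ at time $\sigma$. Its Dirichlet form $\mathcal E_{\rm sym}$ therefore satisfies

$$\|Y\|_2^2\le\sigma\,\mathcal E_{\rm sym}(Y)+B\|Y\|_1^2.$$

The biased process preserves counting measure and has the same Dirichlet form. So the squared $\ell^2$ norm $y$ of its law obeys $\dot y\le-2(y-B)/\sigma$, and likewise for the transposed process. Taking $\sigma=T/(n\Lambda)$ gives

$$p_T(\cdot,\cdot)\le(\Lambda^C/\sqrt T)^n,\qquad1\le T\le t.\tag{3.2}$$

Put $r_i=\frac12\sqrt t\,\Lambda^{-C_2i}$ for $0\le i\le i_*=\lceil12\lambda\rceil$. Choose times with $s_{i+1}-s_i=r_i^2\Lambda^{-25}$ and $s_{i_*+1}=t$. Let $N_i$ count the particles within $3r_i$ of the $p$ target positions at time $s_i$.

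Choose cuts on both sides of each target, at distances between $r_i$ and $2r_i$. They isolate a group of $n\le N_i$ particles, which we dominate by pure exclusion. Each member has at most $r_i$ possible final positions. Restrict expectations to the w.o.p. event that the density and displacement bounds have held so far. By (3.2), the conditional expectation of $e^{2\theta N_{i+1}}$ is at most

$$(\Lambda^C/r_i)^n\,(r_i+7p\,e^{2\theta}r_{i+1})^n\le e^{\theta N_i},$$

if $e^\theta=2\Lambda^C$ and $C_2$ is large. Hence

$$\mathbb Ee^{2\theta N_{i+1}}\le(\mathbb Ee^{2\theta N_i})^{1/2}.$$

Since $N_0\lesssim\Lambda^7$, we obtain $\mathbb Ee^{2\theta N_{i_*}}\le C$. In the last step, (3.2) bounds the required probability by $(C\Lambda^7/r_{i_*})^p\,\mathbb Ee^{\theta N_{i_*}}\le\omega t^{-p/2}$. ∎

### 3.3. Local equilibrium

From now on time $s$ ranges over the *window* $[t,t']$, where $t'=t\Lambda^{150}$. Put

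$$R=\sqrt t\,e^{-\lambda^3},\qquad K=\lfloor\Lambda^{1/7}\rfloor,\qquad\bar m=\max_{[t,t']}m.$$

Both $3\kappa z^2$ and $-\dot z/z$ equal $(2s)^{-1}[1+O(\lambda^3/\Lambda)]$.

We work on a ring of $L$ sites and let $L\to\infty$ before $t\to\infty$. Local expectations converge to those on $\mathbb Z$, so Lemmas 2 and 3 apply. Configurations with fewer than $2K$ particles have vanishing probability and are ignored.

Let $X_j$ be the ordered positions and $g_j=X_{j+1}-X_j-1$. Write $W_j=W(g_j,g_{j+1})$, and similarly for other functions of two gaps. Put $\langle a\rangle=L^{-1}\mathbb E\sum_ja_j$, so that $\langle1\rangle=c$ and $\dot c=-3\langle\nu\rangle$.

*Block* $j$ consists of particles $j,\dots,j+K$. Its span is $G_j=X_{j+K}-X_j$ and its relative density is $u_j=K/(zG_j)$. With $P$ the law at time $s$, define

$$\mathcal D=\frac1L\sum_{\eta\to\eta'}\big(\sqrt{P(\eta')}-\sqrt{P(\eta)}\big)^2,\qquad\epsilon=\frac1K\Big(\frac{\langle1+u^2\rangle}s+\mathcal D\Big),$$

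where the sum runs over all right hops of pure exclusion.

A term of size $O(\omega Rt^{-2})$ is called *negligible*. By Lemma 2(c), it is smaller than $c/s$ by every power of $\Lambda$, and so is $O(\epsilon)$.

The next lemma is a quantitative one-block estimate in the sense of [13].

**Lemma 4.** *Let $V$ be supported in $|g|\le CR$, with $\|V\|_2\lesssim\kappa/R$. Let $a_j$ be bounded, and change by $O(1/K)$ when the inner particles of block $j$ are rearranged. Then, for $0\le i\le K-2$,*

$$\langle a_jV_{j+i}\rangle=\Big(\sum V\Big)z^2\langle au^2\rangle+O(\epsilon),\qquad\langle a\,1_{g=0}\rangle=z\langle au\rangle+O(sz\epsilon).$$

*The same holds for blocks of $K-3$ gaps.*

*Proof.* We may assume that $a_j$ is unchanged by rearrangements. The error is controlled by applying that case to $|V|$ and to $a=1$.

Fix the end particles of a block and the configuration outside it. Let $P_0$ be the probability of this set, $\pi$ its uniform measure, and $\mathcal D_0$ the sum of $(\sqrt{P(\eta')}-\sqrt{P(\eta)})^2$ over hops within it. Put $Y=\sqrt{P/\pi}$ and $y=K/G$. The two gaps on which $V$ depends have marginal

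$$\pi(g)=\binom{G-|g|-3}{K-3}\Big/\binom{G-1}{K-1}.$$

For $G\ge RK^3$ this is $y^2(1+O(1/K))$ on the support of $V$, and is of order $y^2$ for $|g|\le G/K$.

Let $\hat Y(g)=\pi(Y^2\mid g)^{1/2}$. Uniform compositions of successive integers can be coupled by adding a unit to part $l$ with probability proportional to $g_l+1$. So the conditional laws given $g$ and $g+e_1$, or $g+e_2$, can be coupled by transferring one vacancy from another gap. There are at most $K$ choices of that gap. Each transfer takes at most $K$ hops, made by distinct particles. The triangle and Cauchy–Schwarz inequalities give

$$\mathcal E_{G/K}(\hat Y)\lesssim y^{-2}K^2\mathcal D_0.\tag{3.3}$$

*Case $RK^3\le G\le K^2/z$.* The variance bound gives

$$\pi[(\hat Y-\sqrt{P_0})^2]\le2\,\mathrm{Var}_\pi Y\lesssim G^2\mathcal D_0.$$

By (3.1) with $\sigma=G/K$, the squared normalized $L^4$ norm of $\hat Y-\sqrt{P_0}$ on $|g|\le CR$ is $O(\lambda^3K^2y^{-2}\mathcal D_0)$. Therefore

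$$\Big|\sum\pi V\hat Y^2-y^2P_0\sum V\Big|\lesssim\kappa\,(y^2P_0/K+\lambda^3K^3\mathcal D_0).$$

*Case $G>K^2/z$.* Apply (3.1) to $\hat Y$ itself, with $\sigma=K/z$. Both terms on the left are $O(\kappa z^2P_0/K^2+\kappa\lambda^3K^2\mathcal D_0)$.

*Case $G<RK^3$.* Four particles lie within distance $G$. Lemma 3 and a dyadic sum over $G$ show that both contributions are negligible.

Each hop belongs to at most $K$ blocks, and $\kappa\lambda^3K^4\lesssim1/K$. Summing proves the first formula.

For the second, use the marginal of one gap, for which $\pi(0)=y(1+O(1/K))$. Replace (3.1) by $Y(0)^2\lesssim\operatorname{avg}_{g\le\sigma}Y^2+\sigma\,\mathcal E_\sigma(Y)$. In the first two cases the error is $O((y+z)P_0/K+K^4\mathcal D_0/z)$. The third case is negligible after multiplication by $z$. Sum and use $K^5/(sz^2)\lesssim1/K$.

Finally, let $\tilde u$ be the density of the shorter blocks. The two versions of the first formula, with $V=W$ and $a=1$, give $\langle\tilde u^2\rangle=\langle u^2\rangle+O(s\epsilon)$. So the same $\epsilon$ serves for both. ∎

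Call a weight $a_j$ *slow* if it is a smooth, translation-invariant function of the positions within $\omega\sqrt t$ of $X_j$, and satisfies the following bounds. It is $O(\omega)$, its first position derivatives are $O(\omega t^{-1/2})$, and its second position derivatives and time derivative are $O(\omega/t)$.

**Lemma 5.** *For a slow weight and any part of the window,*

$$\int\langle a(\nu-W)\rangle\,\frac{ds}z=O(\bar m/K).$$

*Proof.* We use $\varphi$ as a corrector, as in [14]. The factor $z(t)/z(s)$ can be absorbed into $a$. Lemma 3 gives $\langle a\varphi\rangle=O(\omega R^2t^{-3/2})$. It thus suffices to show that $\frac d{ds}\langle a\varphi\rangle-\langle aQ\varphi\rangle$ is negligible. By Lemma 1(b), $\sum|\nabla\varphi|\lesssim R$. Lemma 3 bounds the error terms as follows.

* Hops blocked by an outer neighbor contribute $\omega t^{-2}\sum|\nabla\varphi|$.
* The reaction of another triple may destroy or create the given triple, or change its weight. If the two triples share two particles, the contribution is $\omega Rt^{-2}$. Otherwise it is $\omega R^2t^{-5/2}$.
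* Products of an increment of $a$ with an increment of $\varphi$ contribute $\omega t^{-1/2}\cdot Rt^{-3/2}$.
* In the hopping generator applied to $a$, the drift $b\sum_i\partial_ia$ vanishes by translation invariance. There remain $O(\omega/t)$ per nearby particle and $O(\omega t^{-1/2})$ per nearby adjacent pair. Multiplied by $\varphi$, these terms and $\partial_sa$ contribute $O(\omega Rt^{-2})$. ∎

### 3.4. Entropy

Let $N(\eta)$ be the number of particles. Define

$$S=\frac1L\sum_\eta P(\eta)\ln\frac{P(\eta)}{z^{N(\eta)}},\qquad F=\frac Sz,\qquad\Gamma=\frac{\langle(u-1)^2\rangle+K^{-1/2}s\mathcal D}z.$$

Note that $s\epsilon/z\lesssim K^{-1/2}(m+\Gamma)$.

**Lemma 6.** *Throughout the window, and for $t\le s_1\le s_2\le t'$,*

$$m\ln m-m\le F\le-m+C\sqrt{m\Gamma}+CK^{-1/2}(m+\Gamma),\tag{3.4}$$

$$F(s_2)-F(s_1)+\frac18\int_{s_1}^{s_2}\Gamma\,\frac{ds}s\le K^{-1/3}\bar m.\tag{3.5}$$

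*Proof. Static bounds.* The lower bound in (3.4) is subadditivity of Shannon entropy.

For the upper bound, divide the ring into boxes of length $\ell=\lceil K^3/z\rceil$ and condition on their particle numbers $N$. The Shannon entropy of these numbers is nonnegative. So the tensorized logarithmic Sobolev inequality gives

$$S\le C\ell^2\mathcal D+\frac1L\,\mathbb E\sum_{\rm boxes}\Big[-\ln\binom\ell N-N\ln z\Big].$$

Here $\ell^2\lesssim s/K$. With $y=N/(z\ell)$ and $N\ge1$, the bracket is at most

$$N\ln y-N+1+\ln N+N^2/\ell.$$

The last term contributes $O(\omega/t)$ by Lemma 3.

Put $l(u)=\ln\max(u,1/10)$. If $y\le1/30$, then $N\ln y+1+\ln N\le\sum_{j\in\rm box}l(u_j)$. Otherwise $N\ge K^3/30$. The first $N-K$ particles then have their blocks inside the box, and $\sum1/u_j\le z\ell$ over them. Jensen's inequality gives the same bound up to $O(N/K)$. Thus

$$S\le\langle l(u)\rangle-c+O(s\epsilon).\tag{3.6}$$

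Since $l(u)\le|u-1|$, this proves (3.4).

*Sharp dynamic bound.* We use the relative entropy method [13], with a product of three-body factors in the reference state. The analogous product of pair factors is familiar from the dilute Bose gas [15].

Let $\mathcal J=\prod_jJ_j$, $\tilde P=P/\mathcal J$ and $H=S-\langle\ln J\rangle$. By Lemma 3, $H-S=O(\omega R^2t^{-3/2})$. If $\mathsf r$ denotes the transition rates, then

$$\dot H=-\frac{\dot z}zc+\frac1L\sum_{\eta\to\eta'}P(\eta)\,\mathsf r(\eta,\eta')\ln\frac{z^{N(\eta)-N(\eta')}\tilde P(\eta')}{\tilde P(\eta)}.$$

Assign a number $v>0$ to each reaction. Apply $\ln x\le x-1$ to hops, and $\ln x\le-3\ln v+v^3x-1$ to reactions. Regrouping by the final configuration gives

$$\dot H\le-\frac{\dot z}zc-3\langle\nu\ln v\rangle+T_1+T_2,\tag{3.7}$$

where

$$T_1=\frac1L\mathbb E\Big[\sum_{\text{hops }\eta''\to\eta}\mathsf r\,\frac{\mathcal J(\eta'')}{\mathcal J(\eta)}-\text{total exit rate of }\eta\Big],$$

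$$T_2=\frac{z^3}L\mathbb E\sum_{\text{reactions }\eta''\to\eta}\mathsf r\,v^3\,\frac{\mathcal J(\eta'')}{\mathcal J(\eta)}.$$

For pure exclusion the total entrance and exit rates agree. A hop changes at most three factors of $\mathcal J$. Expanding their product to first order therefore gives $T_1=\langle Q^*J/J\rangle$, up to errors of two kinds.

First, an outer neighbor may touch a triple. This costs $\omega t^{-2}(1+\sum|\nabla J|)$. Second, two factors may change together. This costs $\omega t^{-2}R\,\mathcal E(J)$ if they share a gap, and $\omega t^{-5/2}(\sum|\nabla J|)^2$ otherwise. All these terms are negligible, so

$$T_1\le-\langle W^*\rangle+O(\epsilon).\tag{3.8}$$

Let $A(u)$ be a smooth monotone truncation of $\ln u$. It equals $\ln u$ for $|\ln u|\le\lambda^2$, is constant on each side for $|\ln u|\ge\lambda^2+1$, and satisfies $|A(u)|\le|\ln u|$. For the reaction of particles $j,j+1,j+2$ choose

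$$\ln v_j=\frac1{K-3}\sum_{i=j+3-K}^{j-1}A(u_i).$$

This is a slow weight. After the reaction, the blocks in this sum become exactly the blocks of $K-3$ gaps covering the reaction site. Their spans are unchanged.

In $T_2$, the ratio $\mathcal J(\eta'')/\mathcal J(\eta)$ equals $J(g)$ for the inserted triple, unless another particle is within $CR$. These exceptions contribute at most $\omega z^3Rc$, which is negligible. Now use convexity of the exponential and $e^{3A(u)}\le u^3+e^{-3\lambda^2}$. A block of span $G$ covers $G$ sites, so

$$T_2\le(1+O(1/K))\,\kappa z^2\langle\tilde u^2\rangle+O(\kappa z^3e^{-3\lambda^2}+\epsilon)=\langle W^*\rangle+O(\epsilon).$$

The last step uses Lemmas 4 and 2(c). Together with (3.8), this gives $T_1+T_2\le O(\epsilon)$.

The remaining inequalities are understood after division by $z$ and integration in time, with an additive error $O(\bar m/K)$. Lemmas 5 and 4 replace $\langle\nu\ln v\rangle$ by $\kappa z^2\langle u^2A(u)\rangle+O(\lambda^2\epsilon)$. Since $z\dot F=\dot S-(\dot z/z)S$, equations (3.6) and (3.7) give

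$$z\dot F\le-\frac{\langle u^2A(u)-l(u)\rangle}{2s}+C\lambda^2\epsilon\le-\frac{\langle(u-1)^2\rangle}{2s}+C\lambda^2\epsilon.\tag{3.9}$$

The second step uses $(u^2-1)\ln u\ge(u-1)^2$ on $[1/10,e^{\lambda^2}]$. Outside this range the required inequality is immediate.

*Crude dynamic bound.* Repeat (3.7) with $\mathcal J=1$ and $v=e^{-\lambda^2}$. Then $T_1\le0$ and $T_2\lesssim c/s$. For hops use the stronger bound $\ln x\le x-1-(\sqrt x-1)^2$.

Right hops have rate $h\ge1/2$, except those that can trigger a reaction. For the exceptions, $(\sqrt{P'}-\sqrt P)^2\le P+P'$ bounds their share of $\mathcal D$ by $C\langle\nu\rangle$. Hence

$$\dot S\le-\mathcal D/2+C\lambda^2\langle\nu\rangle+Cc/s.$$

Lemmas 5 and 4, together with (3.6), give

$$z\dot F\le-\mathcal D/4+C\lambda^2\langle1+u^2\rangle/s.\tag{3.10}$$

Add (3.9) and (3.10) with weights $1-K^{-1/2}$ and $K^{-1/2}$. Use $u^2\le2(u-1)^2+2$ and $\int_t^{t'}ds/s=150\lambda$. The total error is $O(\lambda^3K^{-1/2}\bar m)$, which proves (3.5). ∎

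### 3.5. Empty regions cannot persist

The dissipation $\Gamma$ can be small if the particles fill only part of the line, at density $z$. We now exclude this possibility.

Set $t_{i+1}=t_i(\ln t_i)^{150}$, with $t_0$ large. Let $L\to\infty$ along a sequence for which $F(t_i)$ has a limit $F_i$ for every $i$. Call the window $[t_i,t_{i+1}]$ *quiet* if $F_i-F_{i+1}\le\lambda^{-2}\bar m$.

**Lemma 7.** *Along quiet windows, $F_{i+1}\le-1+o(1)$.*

*Proof.* By (3.5) and the Cauchy–Schwarz inequality,

$$\int_t^{t'}\Gamma\,\frac{ds}s\lesssim\lambda^{-2}\bar m,\qquad\int_t^{t'}\Big(\frac{\langle|u^2-1|\rangle}s+\epsilon\Big)\frac{ds}z=o(\bar m).\tag{3.11}$$

By Lemmas 5 and 4, the increments of $m$ are $\int\langle1-u^2\rangle\,ds/(2sz)+o(\bar m)$. So $m=\bar m(1+o(1))$ throughout the window. Applying (3.4) at a time when $\Gamma=o(\bar m)$, and then (3.5), gives $F_{i+1}\le-\bar m(1-o(1))$.

It remains to derive a contradiction if $\bar m\le\theta_0<1$ along infinitely many quiet windows. Fix $\theta_0<\theta<\theta'<1$ and small $\varepsilon,\delta>0$.

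*Step 1: the coarse-grained density stays low.* Put $\ell_0=\Lambda^{70}\sqrt t$. Let $w$ be a fixed smooth even probability density, rescaled to have support in $[-\ell_0,\ell_0]$. Let $\Phi$ be a mollification of $(U-\frac{\theta_0+\theta}2)^+$ satisfying $(U-\theta)^+\le\Phi(U)\le(U-\theta_0)^+$. Define

$$U(x)=\frac1z\sum_jw(x-X_j),\qquad\Psi=\frac1L\,\mathbb E\int\Phi(U(x))\,dx.$$

At time $t$, Lemma 2 gives $\mathrm{Var}\,U/m^2\lesssim\Lambda^{33}/(c\ell_0)=o(1)$. Hence $\Psi(t)=o(\bar m)$.

Define $s_*$ by $s_*z(s_*)=\ell_0/\delta$ if $b>0$, and by $\sqrt{s_*}=\ell_0/\delta$ if $b=0$. Then $2t<s_*<t'/2$. For $s\le s_*$,

$$z\ell_0\gtrsim\delta\sqrt\Lambda,\qquad s\lesssim\ell_0^2/\delta^2,\qquad bz/\ell_0\le1/(\delta s).\tag{3.12}$$

Let $a=w*\Phi'(U)$, and let $a_j,a'_j,a''_j$ be its value and derivatives at $X_j$. Integration by parts gives

$$\sum_ja'_j=0,\qquad\sum_ja''_j=-z\int\Phi''(U)\,U'^2\le0.$$

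Each adjacent pair suppresses one right and one left hop. Taylor expansion of the generator therefore yields, up to a negligible term,

$$z\dot\Psi\le-\frac{\dot z}z\langle a\rangle-3\langle a\nu\rangle-b\langle a'(1_{g=0}-z)\rangle+O\Big(\frac{\langle\nu\rangle}{z\ell_0}+\frac c{z\ell_0^3}\Big).$$

The weight $a_j$ is slow. Both $a_j$ and $\ell_0a'_j$ are bounded, and change by $O(K/(z\ell_0))=O_\delta(1/K)$ under rearrangement of a block. Lemmas 4 and 5 and (3.12) thus bound the increase of $\Psi$ by $C_\delta$ times the second integral in (3.11), plus $o(\bar m)$. Hence $\Psi(s)=o(\bar m)$ for all $s\le s_*$.

Pass to the infinite line. By (3.11), choose $s\in[s_*/2,s_*]$ with $\langle u^2\rangle\le2c$. Below, $c$ and $z$ denote their values at this time, and $T=\varepsilon s$. Let $\bar p$ be the density of adjacent pairs averaged over $[s,s+T]$. Lemma 4 and (3.11) give

$$\bar p\ge(1-\varepsilon-o(1))\,cz.\tag{3.13}$$

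*Step 2: the density seen from a particle.* Let $\mathbb P^0$ be the law at time $s$ conditioned on a particle at $X_0=0$. It is stationary under shifts of the labels. Put

$$M^\pm=\sup_{i\ge1}\frac i{|X_{\pm i}|+2\ell_0}.$$

For $i\ge2K$ we have $X_i\ge\sum_{l=0}^{i-K}1/(zu_l)$. So $i/X_i$ is at most $2z$ times the average of $u_0,\dots,u_{i-K}$. Smaller $i$ contribute at most $K/\ell_0\le z$. The $L^2$ maximal ergodic inequality gives $\mathbb E^0(M^\pm)^2\lesssim z^2$.

If particle $j$ has $M^+>\theta'z$, then some interval $I=[X_j-\ell_0,X_{j+i}+\ell_0]$ satisfies $\int_IU>\theta'|I|$. Hence

$$\int_I\Phi(U)\ge(1-\theta/\theta')\int_IU.$$

Each such particle has its whole kernel $w$ inside its interval. From any finite family of intervals one can select a subfamily with the same union and overlap at most two. Counting per unit length gives $c\,\mathbb P^0(M^+>\theta'z)\lesssim z\Psi=o(c)$. The same argument applies to $M^-$. With the second-moment bound,

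$$\mathbb E^0\max(M^\pm,\theta'z)=(\theta'+o(1))\,z.\tag{3.14}$$

*Step 3: adjacent pairs are too rare.* Dominate the process after time $s$ by pure exclusion.

Suppose $b>0$. The exclusion current is $b$ times the difference between the particle and pair densities. Therefore

$$\bar p\le c\,\big[1-\mathbb E^0X_0(s+T)/(bT)\big],\tag{3.15}$$

where $X_0$ follows the exclusion dynamics.

For $0<\alpha<1$, consider a semi-infinite exclusion system $Y_0<Y_1<\cdots$. Take its spacings independent and geometric on $\{1,2,\dots\}$, with parameters

$$p_l=\alpha\,[1-(\bar h/h)^l],\qquad l\ge1.$$

With $p_0=0$, these solve the traffic equations $p_l=hp_{l+1}+\bar hp_{l-1}$. So this product law of spacings is stationary [16]. The mean velocity of $Y_0$ is $h(1-p_1)-\bar h=b(1-\alpha)$. If $X_l$ and $Y_l$ receive the same attempts, the inequalities $Y_l\le X_l$, $l\ge0$, are preserved.

Given the configuration at time $s$, take $\alpha=(1+\varepsilon)\max(M^+,\theta'z)$. Then $X_l\ge(1+\varepsilon)l/\alpha-2\ell_0$. The variables $\alpha(Y_l-Y_{l-1})$ have uniformly bounded small exponential moments, and their means tend to 1 geometrically. Thus

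$$\mathbb E\sup_l\,[Y_l-Y_0-(1+\varepsilon)l/\alpha]\le C_\varepsilon/\alpha.$$

We can therefore arrange $Y_l\le X_l$ initially by a left shift of mean at most $2\ell_0+C_\varepsilon/z$. The exceptional event $\alpha\ge1$ has probability $O(z^2)$, and on it the mean displacement is at least $-T$. Equations (3.14) and (3.15) now give

$$\bar p\le\big[(1+\varepsilon)\theta'+C_\varepsilon\delta+o(1)\big]\,cz.\tag{3.16}$$

Suppose instead that $b=0$, and let $k_\sigma$ be the random-walk kernel. By Liggett's inequality and Cauchy–Schwarz, the pair density at time $s+\sigma$ is at most

$$\mathbb E[(k_\sigma*\eta_s)(0)^2]=c\,\mathbb E^0\sum_ik_{2\sigma}(X_i).$$

The kernel decreases with distance, and at most $M^\pm(x+2\ell_0)$ particles lie within distance $x$ on the corresponding side. Summation by parts gives

$$\sum_ik_{2\sigma}(X_i)\le C\sigma^{-1/2}+(M^++M^-)\big(\tfrac12+C\ell_0\sigma^{-1/2}\big).$$

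Averaging over $\sigma\le T$ and using (3.14) again gives (3.16).

Choose $\varepsilon$ small, and then $\delta$ small. Then (3.16) contradicts (3.13). ∎

### 3.6. Proof of the theorem

Index the quantities of each window by $i$. We have $\Lambda_i\asymp i\ln i$ and $\lambda_i\sim\ln i$. By (3.4), $F_i\ge-1$.

Suppose that only finitely many windows are quiet. Then $F_i$ eventually decreases, and $\sum\lambda_i^{-2}\bar m_i<\infty$. Thus $\liminf\bar m_i=0$, and (3.4) gives $\lim F_i\ge0$. Averaging the upper bound in (3.4) over a window and using (3.5) gives

$$F_{i+1}\lesssim\bar m_i+F_i-F_{i+1}\lesssim\lambda_i^2(F_i-F_{i+1}).$$

So $F_i$ tends to zero faster than every power of $i$. But Lemma 2(c) gives $F_i\ge\lambda_i^{-2}\bar m_i\ge\Lambda_i^{-29}$, a contradiction.

Hence infinitely many windows are quiet, and $F_i$ decreases across all the others. Lemma 7 gives $F_i\to-1$. For $s\in[t_i,t_{i+1}]$, (3.4) and (3.5) yield

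$$m(s)\ln m(s)-m(s)\le F_i+K_i^{-1/3}\bar m_i.$$

Evaluating this at the maximum of $m$ shows that $\bar m_i$ is bounded. It follows that $m\ln m-m+1\to0$. This nonnegative convex function vanishes only at $m=1$, so $c(t)/z(t)\to1$. ∎

## 4. DISCUSSION

The relative-coordinate argument of [1] correctly predicts that the bias leaves the three-particle walk marginally recurrent. However, the hard core acts whenever two of the particles touch, however distant the third may be. It is therefore felt at every scale between the lattice spacing and $\sqrt t$. The resulting oblique reflection multiplies the flux into the reaction zone by $1+b^2/3$. The reaction probability acts only at the corner of the wedge and drops out. The single isotropic amplitude is thus replaced by a one-parameter family.

The theorem gives no rate of convergence. The corrections predicted for isotropic hopping are of relative order $(\ln t)^{-1/2}$ and are large at accessible times [6], so a numerical test of (1.2) would have to allow for them. We have not treated $k\ne3$. The assumption $\rho<1$ enters in Lemma 2(c) and in the positivity of $P$.
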